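\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{main}{Theorem}
\newtheorem*{cgh}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{summary}{Abstract}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Int}{\operatorname{Int}}

\title{Tight contact structures of infinite torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

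\begin{document}
\maketitle

\begin{summary}
We construct, on a closed irreducible $3$-manifold, a tight contact structure which is isotopic to its own Lutz modifications along a pre-Lagrangian torus. Its Giroux torsion is therefore infinite. This answers a question of Colin, Giroux and Honda. We deduce that their finiteness theorem for tight structures of given torsion fails for the one value it leaves out, namely~$\infty$.

\smallskip\noindent
\textit{Keywords}: tight contact structure, Giroux torsion, Lutz modification, bypass, gluing.

\smallskip\noindent
\textit{AMS codes}: 57K33, 53D10.
\end{summary}

\bigskip

The two theorems below show that the hypothesis on the torsion in the finiteness theorem for tight contact structures is neither automatic nor removable.

\begin{main}\label{t:infinite}
There are a closed irreducible $3$-manifold $V$, a tight contact structure $\xi$ on $V$ and a non-separating pre-Lagrangian torus $T\subset V$ such that, for every $n\in\N$, the Lutz modification of $\xi$ of coefficient $n$ along $T$ is isotopic to $\xi$. In particular, $\xi$ has infinite torsion.
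\end{main}

\begin{main}\label{t:many}
There is a closed $3$-manifold which carries infinitely many pairwise non-isomorphic tight contact structures of infinite torsion.
\end{main}

Recall that the \emph{torsion} of $(V,\xi)$, introduced by E.~Giroux \cite{Gi3}, is the supremum of the integers $n$ such that
\[
\bigl(\R^2/\Z^2\times[0,2\pi n],\ \ker(\cos t\,dx-\sin t\,dy)\bigr)
\]
embeds in $(V,\xi)$. A torus is \emph{pre-Lagrangian} if its characteristic foliation is linear. The Lutz modification of coefficient $n$ along such a torus inserts a layer in which the contact planes make $n$ full turns. The most general form of the isotopy finiteness theorem of V.~Colin, E.~Giroux and K.~Honda is the following.

\begin{cgh}[{\cite[Th\'eor\`eme 6]{CGH}}]
For a closed $3$-manifold $V$ and an integer $n$, there are finitely many tight contact structures of torsion $n$ on $V$, up to isotopy and Dehn twists along tori.
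\end{cgh}

The same authors ask whether tightness forces the torsion to be finite \cite[Question 5]{CGH}, in which case their theorem would account for all tight structures. A positive answer is recorded as a conjecture in \cite[Lecture 10]{We}. Finiteness was known on torus bundles \cite{Gi3}, for universally tight structures along certain tori \cite{Co3}, and along non-separating tori under a hypothesis on the twisted Heegaard Floer invariant \cite{GH}. The torsion vanishes for strongly fillable structures \cite{Ga} and, more generally, when the untwisted invariant is non-zero \cite{GHV}. Recent applications such as \cite{BC} use the finiteness theorem with its bound on the torsion. Theorem~\ref{t:infinite} disproves the conjecture, and Theorem~\ref{t:many} shows that the finiteness theorem is false for $n=\infty$, even up to arbitrary diffeomorphisms.

\medskip

Both theorems come from two independent results. The first is an explicit example with boundary.

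\begin{main}\label{t:boundary}
Let $M$ be the oriented manifold obtained from $T^2\times[0,1]$ by attaching three $1$-handles, each joining the two boundary tori. Then $M$ carries a tight contact structure $\zeta$ with convex boundary which is isotopic, relative to $\partial M$, to its Lutz modifications of all coefficients $n\in\N$ along a pre-Lagrangian torus isotopic to $T^2\times\{1/2\}$.
\end{main}

The second allows us to close up the example.

\begin{main}\label{t:closing}
Every compact connected tight contact $3$-manifold $M$ with non-empty convex boundary embeds in a closed tight contact $3$-manifold $V$. If $M$ is irreducible, $V$ can be chosen irreducible.
\end{main}

The closures of J.~Baldwin and S.~Sivek \cite{BS} give such an embedding when a Floer-theoretic invariant of $M$ is non-zero; no such hypothesis is made here. The reader should know that Theorem~\ref{t:closing}, applied to a handlebody constructed in \cite{Ho2}, is incompatible with A.~Wand's published theorem that Legendrian surgery preserves tightness of closed manifolds \cite{Wa}. We use neither that handlebody nor that theorem. Section~\ref{s:surgery} explains the conflict and points to the step of \cite{Wa} that we cannot justify.

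\medskip

The method is as follows. In Theorem~\ref{t:boundary}, the cocore of each handle is a convex disk with three dividing arcs. Moving a cocore transfers a bypass from one face of the thickened torus to the other. We choose the gluing so that all the moves which can occur are controlled, which gives tightness by Honda's state traversal method \cite{Ho2}, and so that a cycle of six moves adds a full turn on one face while removing nothing from the other (Section~2). For Theorem~\ref{t:closing}, we first attach handles so that the positive and negative regions of the boundary become simply connected in a tight cover. We then run in this cover the argument that Colin \cite{Co2} runs in the universal cover (Section~3). Section~4 concludes, and Section~1 gathers the known results on which the proofs rest.

\section{Tools from contact geometry}

Contact structures are positive and cooriented, and isomorphisms preserve coorientations. The dividing set of a convex surface is denoted by $\Gamma$, and its positive and negative regions by $R_\pm$. We use Giroux's flexibility theorem, Legendrian realization and edge rounding \cite{Gi1,Ho1} without further mention. In particular, we glue convex surfaces as soon as their signed dividing sets match.

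\subsection{Bypasses}

An \emph{attaching arc} on a convex surface is a Legendrian arc $a$ which meets $\Gamma$ transversally, at its two ends and at exactly one interior point. We need three standard facts \cite{Ho1,Ho2}.

\begin{itemize}
\item[(B1)] In a disk around $a$, the dividing set consists of three parallel chords. Attaching a bypass along $a$ on the positive side turns this picture counterclockwise by $2\pi/3$ and changes nothing else. Seen from the new surface, the layer between the two surfaces is a bypass layer on the negative side.
\item[(B2)] Two bypasses attached along the same arc on opposite sides form an overtwisted disk.
\item[(B3)] Suppose that one half of $a$ cobounds a bigon with an arc of $\Gamma$ which avoids the other end of $a$. Then on one side the attachment creates a contractible dividing curve, and on the other side it is \emph{trivial}. In a tight manifold, a trivial bypass exists in every invariant neighbourhood of the surface. Its layer is isotopic to an invariant one, and the reverse bypass is trivial too.
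\end{itemize}

On a convex disk with Legendrian boundary in a tight manifold, every bypass is either trivial or attached along an arc meeting three distinct chords \cite{Ho2}.

\subsection{Gluing along disks}\label{s:disks}

Let $D,D'$ be disjoint disks with Legendrian boundary in the convex boundary of a contact manifold. Suppose that an orientation-reversing diffeomorphism $D\to D'$ matches their dividing sets and exchanges the signs. We can then attach a \emph{handle} $D\times[0,1]$, with its invariant contact structure, along the \emph{feet} $D$ and $D'$, and round the edges. If $D$ has $n$ chords, the new dividing set runs $2n$ times along the handle. It cuts the side of the handle into $2n$ bands, which join the arcs of $\partial D\setminus\Gamma$ bijectively to those of $\partial D'\setminus\Gamma$. Cutting along the cocore gives back the original manifold.

We write $N|\DD$ for the manifold $N$ cut along $\DD$.

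\begin{theorem}[\cite{Co1,Ho2}]\label{t:discrete}
Let $N$ be a compact overtwisted contact manifold with convex boundary, and $\DD$ a finite system of disjoint, properly embedded convex disks with Legendrian boundary. There is a sequence $\DD=\DD_0,\dots,\DD_p$ of such systems, all with the same boundary, such that $N|\DD_p$ is overtwisted and each $\DD_{i+1}$ is obtained by pushing one disk of $\DD_i$ across a bypass contained in $N|\DD_i$.
\end{theorem}

Indeed, a smooth isotopy relative to the boundary moves $\DD$ off an overtwisted disk, and isotopy discretization decomposes this isotopy into bypass moves.

A dividing set on a disk is \emph{$\partial$-parallel} if each of its components cuts off a half-disk containing no other component. No attaching arc then meets three distinct chords. If $N|\DD$ is tight, all the moves above are therefore trivial, and we get:

\begin{corollary}[\cite{Co2,Ho2}]\label{c:parallel}
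If the disks of $\DD$ have $\partial$-parallel dividing sets and $N|\DD$ is tight, then $N$ is tight. In particular, attaching handles with one or two chords preserves tightness.
\end{corollary}

\subsection{Basic slices and stacks}

Put $\omega=e^{2\pi i/3}$, $\Lambda=(1-\omega)\Z[\omega]$ and $T=\C/\Lambda$. Give $Y=T\times\R$ the tight contact structure defined by
\[
\operatorname{Re}(e^{it}dz)=\cos t\,dx-\sin t\,dy .
\]
The characteristic foliation of $T\times\{t\}$ is directed by $ie^{-it}$. The form is invariant under the translations of $T$ and under $(z,t)\mapsto(\omega z,t-2\pi/3)$.

Let $v$ be one of the six shortest non-zero vectors of $\Lambda=H_1(T)$, and choose $t_v$ with $ie^{-it_v}\in\R_{>0}\,v$. Perturb the boundary tori of $T\times[t_v,t_v+2\pi/3]$ into convex tori with two dividing curves. Their directions $v$ and $\bar\omega v$ form a basis of $\Lambda$, so this is a \emph{basic slice}. We say that it has \emph{type}~$v$.

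By \cite[Proposition 4.7]{Ho1}, for given boundary foliations with these dividing sets there are exactly two basic slices up to isotopy relative to the boundary. They are distinguished by their relative Euler classes, which are opposite, so they are the slices of types $v$ and $-v$. Moreover, a bypass which changes the slope of a convex torus with two dividing curves produces a basic slice \cite{Ho1}. Translations preserve the type of a slice, and the rotation $z\mapsto\omega z$ multiplies it by $\omega$.

\begin{definition}
A \emph{stack} of length $r\ge1$ is a union of $r$ basic slices whose types, from bottom to top, are $v,\bar\omega v,\dots,\bar\omega^{r-1}v$. It \emph{starts at} $v$ and \emph{ends at} $\bar\omega^rv$.
\end{definition}

\begin{lemma}\label{l:stack}
A stack is determined, up to isotopy relative to the boundary, by $v$, $r$ and its boundary foliations. It is tight, and it contains a pre-Lagrangian torus along which the Lutz modification of coefficient $n$ gives a stack of length $r+3n$ starting at $v$.
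\end{lemma}

\begin{proof}
Given two such stacks, make their intermediate convex tori coincide by an isotopy, and apply the uniqueness of basic slices to each slice. It follows that the stack is isomorphic to the region of $Y$ between convex perturbations of the levels $t_v$ and $t_v+2\pi r/3$. The other assertions are clear in this model.
\end{proof}

\section{A thickened torus with three handles}

This part proves Theorem~\ref{t:boundary}. All indices are taken modulo $3$.

\subsection{Dividing sets on the hexagonal torus}

The tiling of $\C$ by unit equilateral triangles with vertices in $\Z[\omega]$ descends to $T$. There it has three vertices, labelled by $\Z[\omega]/\Lambda=\Z/3$, three \emph{black} triangles $\Delta_j$ with corners $j$, $j+1$, $j+1+\omega$, and three \emph{white} triangles. Each of the nine edges is a side of one black triangle. Let $E_{j,c}$ be the side of $\Delta_j$ going from the vertex $c$ to the vertex $c+1$. As a vector, it equals $\omega^{c-j}$. The sides of a white triangle are the three edges $E_{j,c}$ with a given value of $j+c$.

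A \emph{state} is an element $k=(k_0,k_1,k_2)$ of $(\Z/3)^3$. We write $e_0,e_1,e_2$ for the standard basis, $\one=(1,1,1)$ and $|k|=k_0+k_1+k_2\in\Z/3$. Let $G_k\subset T$ be the graph formed by the three vertices and the three edges $E_{j,k_j}$. Let $\Gamma_k$ be the dividing set whose positive region is a thin regular neighbourhood of $G_k$.

Let $D_j$ be the disk obtained from $\Delta_j$ by cutting off its corners, inside the neighbourhoods of the vertices, and pushing its sides slightly outwards. These three disks are disjoint, and outside them $\Gamma_k$ does not depend on $k$. In $D_j$, the set $\Gamma_k$ consists of three parallel chords: two run along $E_{j,k_j}$, and the third cuts off the opposite corner. Rotating $D_j$ by $2\pi/3$ replaces $k_j$ by $k_j+1$.

Up to isotopy, a single attaching arc in $D_j$ meets all three chords. It crosses $E_{j,k_j}$ and follows the altitude of $\Delta_j$ to the opposite corner. Let $L(k,j)\cong T\times[0,1]$ be the layer obtained by attaching a bypass from above along this arc. By (B1), it has dividing set $\Gamma_k$ at the bottom and $\Gamma_{k+e_j}$ at the top.

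A state with $|k|=\pm1$ can be written in a unique way as
\[
k=c\one\pm e_m .
\]
We call $m$ its \emph{odd index}. The edges $E_{m+1,c}$ and $E_{m+2,c}$ then form a cycle of class $\pm\,\omega^{c-m}(\omega-\omega^2)$, and the third edge joins the remaining vertex $c+2$ to this cycle. Hence $\Gamma_k$ consists of two essential curves parallel to
\[
v(k)=\omega^{c-m}v_0,\qquad v_0=\pm(\omega-\omega^2).
\]
The sign of $v_0$ is fixed once and for all by the next lemma.

\begin{lemma}\label{l:layers}
For a suitable sign of $v_0$, the following holds for every state $k=c\one+e_m$.
\begin{enumerate}
\item If $j\ne m+1$, the bypass defining $L(k,j)$ is trivial, and $v(k+e_j)=v(k)$.
\item If $j=m+1$, then $L(k,j)$ is a basic slice of type $v(k)$, and $v(k+e_j)=\bar\omega\,v(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formulas for $v$ follow from
\[
k+e_m=c\one-e_m,\quad k+e_{m+1}=(c+1)\one-e_{m+2},\quad k+e_{m+2}=(c+1)\one-e_{m+1}.
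\]

Let $j=m$. The attaching arc crosses the pendant edge $E_{m,c+1}$, so it cuts off from $R_+$ a bigon containing the vertex $c+2$. Its other end lies next to the vertex $c$, away from this bigon.

Let $j=m+2$. The edges $E_{m,c+1}$ and $E_{m+1,c}$ of $G_k$ are two sides of a white triangle. Its third side is $E_{m+2,c+2}$, which is not in $G_k$. The attaching arc therefore cuts off from $R_-$ a bigon, made of this white triangle and half of $\Delta_{m+2}$. Its other end lies in the white triangle adjacent to $E_{m+2,c}$, which is a different one.

In both cases $\Gamma_{k+e_j}$ has no contractible component, so the bypass is trivial by (B3).

Let $j=m+1$. The slope changes, so $L(k,j)$ is a basic slice, of type $\pm v(k)$. Choose the sign of $v_0$ so that the type is $v(k)$ for $k=e_0$. The translation $z\mapsto z+1$ sends $E_{j,c}$ to $E_{j+1,c+1}$. It changes $(c,m)$ into $(c+1,m+1)$ and preserves both $v(k)$ and the type. The rotation $z\mapsto\omega z$ sends $E_{j,c}$ to $E_{j-1,c}$. It changes $(c,m)$ into $(c,m-1)$ and multiplies both $v(k)$ and the type by $\omega$. These two maps generate a group which permutes the nine layers $L(c\one+e_m,m+1)$ transitively. So the type is always $v(k)$.
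\end{proof}

Together with Lemma~\ref{l:stack}, this gives:

\begin{corollary}\label{c:absorb}
Let $|k|=1$ and $j\in\Z/3$.
\begin{enumerate}
\item If $S$ is a stack starting at $v(k+e_j)$, then $L(k,j)\cup S$ is a stack starting at $v(k)$. Every stack of length at least $2$ starting at $v(k)$ has this form.
\item If $S$ is a stack ending at $v(k)$, then $S\cup L(k,j)$ is a stack ending at $v(k+e_j)$. Every stack of length at least $2$ ending at $v(k+e_j)$ has this form.
\end{enumerate}
\end{corollary}

Here and below, unions of layers are written from bottom to top.

\subsection{Construction of the contact structure}

Put $s=(0,1,2)$. Then $|s|=0$, and $s\equiv e_{m-1}-e_m$ modulo $\one$ for every $m$. Hence
\begin{equation}\label{e:shift}
\text{if $|k|=1$ and $k$ has odd index $m$, then $k+s$ has odd index $m-1$.}
\end{equation}

We have $v(e_0)=v_0$ and $v(e_0+s)=v(\one+e_2)=\bar\omega v_0$. Give $T\times[0,1]$ the contact structure of the stack of length $2$ which starts at $\bar\omega v_0$ and ends at $v_0$, with dividing set $\Gamma_{e_0+s}$ at the bottom and $\Gamma_{e_0}$ at the top. For each $j$, attach a handle from $D_j\times\{1\}$ to $D_j\times\{0\}$, identifying these disks by the rotation of angle $2\pi j/3$. The dividing sets match because $s_j=j$. This defines $(M,\zeta)$. Let $\DD_0$ be the system of the three cocores.

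Let $\DD$ be a system of convex disks isotopic to $\DD_0$ relative to the boundary. The isotopy identifies $W=M|\DD$ with $T\times[0,1]$. We say that $\DD$ has \emph{state} $k$ if $W$ has dividing set $\Gamma_k$ at the top, and hence $\Gamma_{k+s}$ at the bottom. The $j$-th disk then admits at most two kinds of non-trivial bypass moves.
\begin{itemize}
\item \emph{Raising} uses a bypass in $W$ attached to the bottom face. We have $W=L(k+s,j)\cup W_0$, the new complement is $W_0\cup L(k,j)$, and the new state is $k+e_j$.
\item \emph{Lowering} is the reverse move. It uses a bypass in $W$ attached to the top face, and the new state is $k-e_j$.
\end{itemize}

\subsection{Tightness}

\begin{proposition}\label{p:tight}
The contact structure $\zeta$ is tight.
\end{proposition}

\begin{proof}
Call $\DD$ \emph{good} if it has a state $k$ with $|k|\ne0$, and if
\[
S_-\cup(M|\DD)\cup S_+
\]
is tight for every stack $S_-$ ending at $v(k+s)$ and every stack $S_+$ starting at $v(k)$. It is enough to check this for long stacks. The system $\DD_0$ is good, because the union is then a stack. By Theorem~\ref{t:discrete}, it suffices to show that a bypass move turns a good system into a good system.

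Let $\DD$ be good, with state $k$ and complement $W$. Since $W$ is tight, a bypass move is a raising, a lowering, or trivial on the disk. In the last case it changes neither $k$ nor $W$, up to isomorphism.

\emph{If $|k|=1$, no disk can be lowered.} By Lemma~\ref{l:layers}, $L(k,j)$ is an invariant layer or a stack starting at $v(k)$, so $W\cup L(k,j)$ is tight. By (B2), $W$ contains no bypass along the attaching arc of $D_j\times\{1\}$.

\emph{If $|k|=2$, no disk can be raised.} In the same way, $L(k+s-e_j,j)\cup W$ is tight, so $W$ contains no bypass along the attaching arc of $D_j\times\{0\}$.

It remains to compare two systems related by a raising from a state $k$ with $|k|=1$ to the state $k+e_j$. Their complements are
\[
L(k+s,j)\cup W_0\qquad\text{and}\qquad W_0\cup L(k,j).
\]
By Corollary~\ref{c:absorb}(2), the first system is good if and only if $S_-\cup W_0\cup S_+$ is tight for every stack $S_-$ ending at $v(k+s+e_j)$ and every stack $S_+$ starting at $v(k)$. By Corollary~\ref{c:absorb}(1), the second system is good under exactly the same condition. So both the raising and the reverse lowering preserve goodness.
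\end{proof}

\subsection{Creation of torsion}

\begin{lemma}\label{l:pump}
Suppose that $\DD$ has state $e_m$ and that $M|\DD$ is a stack of length $r$ ending at $v(e_m)$. Then $\DD$ is isotopic, relative to the boundary, to a system of state $e_{m+1}$ whose complement is a stack of length $r+1$ ending at $v(e_{m+1})$.
\end{lemma}

\begin{proof}
By \eqref{e:shift}, the state $e_m+s$ has odd index $m-1$. By Lemma~\ref{l:layers}, the bypass defining $L(e_m+s,m+1)$ is trivial. It therefore exists in $M|\DD$, and we can raise the disk $m+1$. The complement loses an invariant layer at the bottom. At the top it gains $L(e_m,m+1)$, a basic slice of type $v(e_m)$. It is now a stack of length $r+1$, and the state is $e_m+e_{m+1}$.

The states $e_{m+1}$ and $e_{m+1}+s$ have odd indices $m+1$ and $m$. So the bypasses defining $L(e_{m+1},m)$ and $L(e_{m+1}+s,m)$ are both trivial. We can thus lower the disk $m$, and this does not change the complement. The state becomes $e_{m+1}$, and $v(e_{m+1})=\bar\omega v(e_m)$.
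\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:boundary}]
The structure $\zeta$ is tight by Proposition~\ref{p:tight}. Apply Lemma~\ref{l:pump} $3n$ times to $\DD_0$. The state runs $n$ times around the cycle
\[
e_0\to e_0+e_1\to e_1\to e_1+e_2\to e_2\to e_2+e_0\to e_0 ,
\]
and we obtain a system $\DD$ of state $e_0$ whose complement is a stack of length $2+3n$ ending at $v_0$.

Let $\phi$ be the end of an isotopy of $M$, relative to the boundary, which takes $\DD_0$ to $\DD$. Since the states agree, we may assume that $\phi^*\zeta=\zeta$ near $\partial M\cup\DD_0$. On $M|\DD_0$, the structure $\phi^*\zeta$ is a stack of length $2+3n$ ending at $v_0$. By Lemma~\ref{l:stack}, it is isotopic relative to the boundary to the Lutz modification of $\zeta$ of coefficient $n$.
\end{proof}

\begin{remark}\label{r:virtual}
The structure $\zeta$ is not universally tight. In the cover which unwraps the three handles, the handles leaving the top of one thickened torus arrive on three different ones. Starting from the state $e_0$, the disks $1$ and $2$ can then both be raised along trivial bypasses. This produces $\Gamma_{\one}$, which has a contractible component. So the gluing theorems for universally tight structures cannot be used to close up $M$.
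\end{remark}

\section{Closing up a tight contact manifold}

This part proves Theorem~\ref{t:closing}. It does not depend on Section~2.

\subsection{Gluing along planes}

\begin{definition}
A \emph{slab} in a contact manifold without boundary is a closed subset parametrized by $\R^2\times[-1,1]$. Its \emph{wall} is $\R^2\times\{0\}$. The slab is \emph{flat} if, for every closed disk $K\subset\R^2$, the open set $(\R^2\setminus K)\times(-1,1)$ contains an oriented Legendrian knot $\ell$ with
\[
\tb(\ell)-\rot(\ell)=-1
\]
which is smoothly isotopic, in this open set, to a circle of the wall surrounding $K$.
\end{definition}

The next lemma isolates the argument of \cite{Co2}.

\begin{lemma}\label{l:walls}
Let $X$ be a contact manifold without boundary, with a locally finite family of disjoint flat slabs. Call \emph{chamber} the union of a component of the complement of the walls with the interiors of the adjacent slabs. If every chamber is tight, then $X$ is tight.
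\end{lemma}

\begin{proof}
Let $O$ be an overtwisted disk. It meets finitely many slabs. In each of them, choose $K$ so large that the part of $O$ in the slab lies in $\Int K\times[-1,1]$, and let $\ell$ be the corresponding knot. Move the wall, by an isotopy with compact support in $(\R^2\setminus K)\times(-1,1)$, so that it contains $\ell$. The chambers do not change. The knot $\ell$ now bounds a disk $D$ in the wall, and $O$ meets the wall only in $\Int D$. Let $\DD$ be the system of these disks.

Thickening $\DD$ and adding a small neighbourhood of $O$, we get a compact submanifold $N$ which contains $O$ in its interior and meets the walls exactly along $\DD$, with $\partial N$ transverse to the walls. Each open slab lies in a chamber, so it is tight and $\tb(\ell)<0$. A small isotopy fixing the knots $\ell$ therefore makes $\partial N$ and the disks convex. Each component of $N|\DD$ lies in a chamber, so $N|\DD$ is tight.

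The dividing set of $D$ consists of $n=-\tb(\ell)$ chords. Its regions satisfy
\[
\chi(R_+)+\chi(R_-)=n+1,\qquad \chi(R_+)-\chi(R_-)=\rot(\ell)=1-n .
\]
Thus $R_+$ is a single disk, and the dividing set is $\partial$-parallel. By Corollary~\ref{c:parallel}, $N$ is tight, which is absurd.
\end{proof}

We shall use two kinds of slabs. Let $R$ be an open oriented surface of genus $g\ge1$ with one end. Choose a Liouville form $\beta$ on $R$, equal to $r\,d\theta$ on the end $\{r\ge1\}$, whose Liouville field $Z$ is gradient-like and Morse--Smale, with one source and $2g$ saddles. Let $\widetilde R\cong\R^2$ be the universal cover.

\begin{lemma}\label{l:flat}
The following slabs are flat:
\begin{enumerate}
\item $\widetilde R\times[-\frac12,\frac12]$, with the form $dt+\beta$;
\item $\R^2\times[-1,1]$, with coordinates $(x,y,u)$ and the form $dy+u\,dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
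(1) The zeros and stable separatrices of $Z$ lift to a tree in $\widetilde R$, whose vertices are the sources. Each finite subtree has a disk neighbourhood along whose boundary $Z$ points outwards. Every point tends to a zero under the backward flow. Hence every compact set $K$ lies in the interior of the image $D$ of such a disk under the forward flow.

The curve $\partial D\times\{0\}$ is a transverse knot. Its self-linking number is $-1$, since the contact planes project isomorphically to $TD$. A $C^0$-close Legendrian approximation of this knot \cite{EH} satisfies $\tb-\rot=-1$.

(2) The curve $(x,y,u)=(2b\cos\tau,\ b\sin^3\tau,\ \frac32\sin\tau\cos\tau)$ is a Legendrian unknot with $\tb=-1$ and $\rot=0$, on which $|u|\le\frac34$. It projects injectively onto a Jordan curve in the $(x,y)$-plane, and this curve surrounds $K$ for large $b$.
\end{proof}

\subsection{Unwrapping the boundary}

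\begin{lemma}\label{l:unwrap}
Let $M$ be as in Theorem~\ref{t:closing}. By attaching handles to $M$, one can obtain a manifold $M'$ and a surjection $\rho\colon\pi_1M'\to F$ onto a free group such that:
\begin{enumerate}
\item $\partial M'$ has positive genus and connected dividing set;
\item the cover of $M'$ associated with $\ker\rho$ is tight;
\item the maps $\pi_1R_\pm\to F$ induced by $\rho$ are injective, where $R_\pm$ are the regions of $\partial M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A handle with one chord whose feet lie on distinct dividing curves merges these curves. By Corollary~\ref{c:parallel}, we may therefore assume that $M$ itself satisfies (1). Its regions $R_\pm$ then have one boundary component and the same Euler characteristic, so $\partial M$ is the double of $R_+$.

Choose disjoint arcs $a_i\subset R_+$ which cut $R_+$ into a disk, and let $b_i\subset R_-$ be their mirror images. Let $p_i,q_i$ be the common ends of $a_i$ and $b_i$. Take disjoint annular neighbourhoods $(a_i\cup b_i)\times[0,6]$, meeting $\Gamma$ along $\{p_i,q_i\}\times[0,6]$. In each annulus draw four disjoint arcs:
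\begin{itemize}
\item in $R_+$, the arcs $a_i\times\{2\}$ and $a_i\times\{4\}$;
\item in $R_-$, an arc from $(p_i,3)$ to $(q_i,1)$ and an arc from $(p_i,5)$ to $(q_i,3)$.
\end{itemize}
These arcs cut each of $R_\pm$ into a central disk and one strip for each $i$. Every arc has a strip on one side and a central disk on the other. Moreover, across $\Gamma$, one of its ends faces a strip and the other faces a central disk. Indeed, the positive strip occupies the interval $(2,4)$ at both $p_i$ and $q_i$, whereas the negative strip occupies $(3,5)$ at $p_i$ and $(1,3)$ at $q_i$.

A thin disk neighbourhood of each arc contains two chords. Pair the disks coming from $R_+$ with those coming from $R_-$, and attach a handle along each pair. Then attach handles with one chord, with feet in $\partial M$, until the dividing set is connected again. This gives $M'$ and (1). Collapsing $M$ to a point and each handle to its core maps $M'$ to a wedge of circles, and this defines $\rho$.

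The associated cover is a tree of copies of $M$, joined by handles with one or two chords. Every compact subset lies in a finite union of such copies and handles, which is tight by Corollary~\ref{c:parallel}. This proves (2).

Finally, consider the components of the complement of $\Gamma$ and the feet in $\partial M$. They are disks and, by construction, each of them meets the boundary of each foot in at most one arc. The region $R_\pm$ of $\partial M'$ is the union of the disks of sign $\pm$ and of bands running along the handles. It retracts onto a graph with a vertex for each disk and an edge for each band. Distinct half-edges at a vertex enter distinct feet, so the map from this graph to the wedge of circles is an immersion. An immersion of graphs is injective on fundamental groups, which proves (3).
\end{proof}

\subsection{Construction of the closed manifold}

\begin{proof}[Proof of Theorem~\ref{t:closing}]
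Take $M'$ and $\rho$ from Lemma~\ref{l:unwrap}, and $(R,\beta)$ as above, with the genus of the regions $R_\pm$ of $\partial M'$. We write $R_a$ for the compact surface $R\setminus\{r>a\}$.

\emph{Step 1: a collar.} On $(R\times\R,\,dt+\beta)$, the vector field $Z+t\partial_t$ is a complete contact field. It is transverse to the boundary of the handlebody $H$ obtained by rounding the edges of $R_1\times[-1,1]$. The dividing set of $\partial H$ is the circle $\{t=0\}$, and the flow identifies the exterior of $H$ with an invariant collar $\partial H\times[0,\infty)$. The signed dividing sets of $\partial M'$ and $\partial H$ agree, so we can form
\[
\widehat M=M'\cup\bigl((R\times\R)\setminus\Int H\bigr).
\]
This is $M'$ with an invariant collar attached. Its cover associated with $\ker\rho$ is tight, because the backward flow pushes every compact subset into the cover of $M'$.

\emph{Step 2: gluing the top to the bottom.} Let $S^1=\R/4\Z$, and let $V_1$ be obtained from $(R\times S^1,\,dt+\beta)$ by replacing $H$ with $M'$. Cutting along $R\times\{2\}$ presents $\pi_1V_1$ as an HNN extension of $\pi_1M'$ along $\pi_1R_\pm$. By Lemma~\ref{l:unwrap}(3), we can form the corresponding HNN extension $G_1$ of $F$. The group $F$ embeds in $G_1$, and $\rho$ extends to a surjection $\pi_1V_1\to G_1$. Let $\widetilde V_1$ be the cover associated with its kernel.

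Since $\pi_1R$ injects into $G_1$, the layer $R\times[\frac32,\frac52]$ lifts to slabs of the first kind in Lemma~\ref{l:flat}. The graph dual to their walls is the Bass--Serre tree of $G_1$. Each chamber is thus isomorphic to the cover associated with $\ker\rho$ of the part of $\widehat M$ strictly between the levels $t=\pm\frac52$. It is tight by Step~1. By Lemma~\ref{l:walls}, $\widetilde V_1$ is tight.

\emph{Step 3: closing the end.} Let $\Sigma$ be the closed surface made of two copies of $R_4$ joined by an annulus. Define an $S^1$-invariant contact form on $\Sigma\times S^1$ as follows. It is $dt+\beta$ over the first copy and $-dt+\beta$ over the second. Over the annulus it is $f\,dt+h\,d\theta$, where $h>0$ and $f/h$ decreases from $\frac14$ to $-\frac14$ with non-zero derivative. The dividing set on $\Sigma$ is one circle, which bounds no disk. This structure is therefore universally tight \cite[Proposition 4.1]{Gi4}.

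Let $V$ be the closed contact manifold obtained from $\Sigma\times S^1$ by replacing $H$, which lies over the first copy, with $M'$. It contains $M$. The torus $\Theta=\{r=3\}\times S^1$ over the first copy splits $V$ into a deformation retract of $V_1$ and a manifold $V_2\cong R_1\times S^1$.

The group $\pi_1\Theta$ injects into $\pi_1V_2$. It also injects into $G_1$. Indeed, the homomorphism $G_1\to\Z$ which counts the stable letter sends the factor $S^1$ to a generator and kills the loop $\{r=3\}$, and this loop has infinite order in $F$. Hence $G_1$ and $\pi_1V_2$ embed in
\[
G=G_1*_{\pi_1\Theta}\pi_1V_2 ,
\]
which is a quotient of $\pi_1V$. Let $\widetilde V$ be the associated regular cover.

The layer $\{2\le r\le4\}\times S^1$ lifts to slabs of the second kind in Lemma~\ref{l:flat}, with $x=\theta$, $y=t+3\theta$ and $u=r-3$. Each chamber is isomorphic to an open subset of $\widetilde V_1$, or to the universal cover of a neighbourhood of $V_2$. In the second case it embeds in the universal cover of $\Sigma\times S^1$, since $\pi_1V_2$ injects into $\pi_1(\Sigma\times S^1)$. So all chambers are tight. By Lemma~\ref{l:walls}, $\widetilde V$ is tight, and therefore so is $V$.

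If $M$ is irreducible, so is $M'$. Cutting $V$ along the incompressible torus $\Theta$, then along the incompressible surface $R_3\times\{2\}$, gives $M'$ and $V_2$. Hence $V$ is irreducible.
\end{proof}

\section{Infinite torsion on closed manifolds}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:infinite}]
The manifold $M$ of Theorem~\ref{t:boundary} is irreducible. By Theorem~\ref{t:closing}, $(M,\zeta)$ embeds in a closed irreducible tight manifold $(V,\xi)$. The torus does not separate $M$, so it does not separate $V$. The isotopies of Theorem~\ref{t:boundary} are relative to $\partial M$ and extend to $V$. The Lutz modification of coefficient $n+1$ has torsion at least $n$, so the torsion of $\xi$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:many}]
For $n\ge1$, let $\eta_n=\ker(\cos nt\,dx-\sin nt\,dy)$ on $T^3=\R^2/\Z^2\times\R/2\pi\Z$. These structures are tight and pairwise non-isomorphic \cite{Gi2,Ka}. The structures $\xi\,\#\,\eta_n$ on $V\#T^3$ are tight \cite{Co1}. They have infinite torsion, since the connected sum can be performed away from any given torsion layer. The prime summands of a closed tight contact manifold are unique up to order and isomorphism \cite{DG}, so these structures are pairwise non-isomorphic.
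\end{proof}

\subsection{A remark on Legendrian surgery}\label{s:surgery}

Honda \cite{Ho2} constructs a tight handlebody of genus $4$ which becomes overtwisted after a Legendrian surgery. By Theorem~\ref{t:closing} it embeds in a closed tight manifold, which the same surgery makes overtwisted. This contradicts \cite[Theorem 1.2]{Wa}.

The step of \cite{Wa} that we cannot justify is the stabilization case in the proof of Corollary~3.7. We use the numbering and notation of the arXiv version. That proof needs an arc collection $\Gamma$ in the page $\Sigma$ with two properties: it detects overtwistedness relative to a curve system $L$, and its image $\varphi(\Gamma)$ under the monodromy misses the stabilization arc $\sigma$. The ends of $L$ are at the ends of $\sigma$.

Corollary~3.6 of \cite{Wa} controls $\Gamma$ only up to isotopies which may carry $\partial\Gamma$ across $\partial L$. It produces $\Gamma$ by arc slides whose domains avoid $\partial L$. Such slides preserve the class of $\Gamma$ in $H_1(\Sigma,\partial\Sigma\setminus\partial L)$, and hence the algebraic intersection number of $\varphi(\Gamma)$ with $\sigma$. We see no reason why this number should vanish.

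\subsection{The universally tight case}

By Remark~\ref{r:virtual}, and since $\pi_1M$ injects into $\pi_1V$, the structures constructed here are not universally tight. We do not settle the following special case of the question of \cite{CGH}.

\begin{question}
Can a universally tight contact structure on a closed $3$-manifold have infinite torsion?
\end{question}

\begin{thebibliography}{GHV}

\bibitem[BS]{BS} J.~Baldwin and S.~Sivek, \textit{A contact invariant in sutured monopole homology}. Forum Math. Sigma \textbf{4} (2016), e12.

\bibitem[BC]{BC} J.~Bowden and V.~Colin, \textit{On the finiteness of Anosov flows on $3$-manifolds via contact geometry}. arXiv:2609.03700.

\bibitem[Co1]{Co1} V.~Colin, \textit{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}. C.~R. Acad. Sci. Paris S\'er. I Math. \textbf{324} (1997), 659--663.

\bibitem[Co2]{Co2} V.~Colin, \textit{Recollement de vari\'et\'es de contact tendues}. Bull. Soc. Math. France \textbf{127} (1999), 43--69.

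\bibitem[Co3]{Co3} V.~Colin, \textit{Sur la torsion des structures de contact tendues}. Ann. Sci. \'Ec. Norm. Sup. \textbf{34} (2001), 267--286.

\bibitem[CGH]{CGH} V.~Colin, E.~Giroux and K.~Honda, \textit{Finitude homotopique et isotopique des structures de contact tendues}. Publ. Math. IH\'ES \textbf{109} (2009), 245--293; arXiv:0805.3051.

\bibitem[DG]{DG} F.~Ding and H.~Geiges, \textit{A unique decomposition theorem for tight contact $3$-manifolds}. Enseign. Math. \textbf{53} (2007), 333--345.

\bibitem[EH]{EH} J.~Etnyre and K.~Honda, \textit{Knots and contact geometry I: torus knots and the figure eight knot}. J. Symplectic Geom. \textbf{1} (2001), 63--120.

\bibitem[Ga]{Ga} D.~Gay, \textit{Four-dimensional symplectic cobordisms containing three-handles}. Geom. Topol. \textbf{10} (2006), 1749--1759.

\bibitem[GH]{GH} P.~Ghiggini and K.~Honda, \textit{Giroux torsion and twisted coefficients}. arXiv:0804.1568.

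\bibitem[GHV]{GHV} P.~Ghiggini, K.~Honda and J.~Van Horn-Morris, \textit{The vanishing of the contact invariant in the presence of torsion}. arXiv:0706.1602.

\bibitem[Gi1]{Gi1} E.~Giroux, \textit{Convexit\'e en topologie de contact}. Comment. Math. Helv. \textbf{66} (1991), 637--677.

\bibitem[Gi2]{Gi2} E.~Giroux, \textit{Une structure de contact, m\^eme tendue, est plus ou moins tordue}. Ann. Sci. \'Ec. Norm. Sup. \textbf{27} (1994), 697--705.

\bibitem[Gi3]{Gi3} E.~Giroux, \textit{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}. Invent. Math. \textbf{141} (2000), 615--689.

\bibitem[Gi4]{Gi4} E.~Giroux, \textit{Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}. Comment. Math. Helv. \textbf{76} (2001), 218--262.

\bibitem[Ho1]{Ho1} K.~Honda, \textit{On the classification of tight contact structures I}. Geom. Topol. \textbf{4} (2000), 309--368.

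\bibitem[Ho2]{Ho2} K.~Honda, \textit{Gluing tight contact structures}. Duke Math. J. \textbf{115} (2002), 435--478.

\bibitem[Ka]{Ka} Y.~Kanda, \textit{The classification of tight contact structures on the $3$-torus}. Comm. Anal. Geom. \textbf{5} (1997), 413--438.

\bibitem[Wa]{Wa} A.~Wand, \textit{Tightness is preserved by Legendrian surgery}. Ann. of Math. \textbf{182} (2015), 723--738; arXiv:1404.1705.

\bibitem[We]{We} C.~Wendl, \textit{Lectures on symplectic field theory}. arXiv:1612.01009.

\end{thebibliography}
\end{document}
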